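\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sX}{\mathcal X}
\newcommand{\sW}{\mathcal W}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Positive holomorphic sectional curvature is not an algebraic condition}
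\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq3$, we construct a smooth projective variety over $\Q(\sqrt2)$ with the following property. One of its two associated complex manifolds has a K\"ahler metric with positive holomorphic sectional curvature, while the other has no K\"ahler metric with semi-positive holomorphic sectional curvature, in any K\"ahler class. The two manifolds are rational and deformation equivalent. Hence the compact K\"ahler manifolds with positive holomorphic sectional curvature, although they are all projective, admit no algebro-geometric characterization. The main tool is a lower bound for the total scalar curvature of such metrics on $\P^1$-bundles.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study the problem of deciding which projective manifolds carry a K\"ahler metric with positive holomorphic sectional curvature ($H>0$ for short). We show that, from dimension three on, the answer is not determined by the underlying algebraic variety.

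The problem goes back to Hitchin \cite{Hit75} and to Yau \cite[Problem~47]{Yau82}, who asked how $H>0$ is related to projectivity, unirationality and rationality. The models are two classical theorems. Positive bisectional curvature characterizes $\P^n$ (Mori, Siu--Yau), and positive Ricci curvature characterizes Fano manifolds (\cite{Yau78}). By means of RC-positivity, X.~Yang \cite{Yan18} proved that a compact K\"ahler manifold with $H>0$ is projective and rationally connected; the projective case is due to Heier--Wong \cite{HW20}. Two of the Hermitian conditions arising from Yang's work, mean curvature positivity and uniform RC-positivity of $T_X$, are now known to be equivalent to rational connectedness (\cite{LZZ25,QSZ26}). For the K\"ahler condition itself, S.~Zhang \cite{Zha26} completed Hitchin's theorem by showing that a compact surface has a K\"ahler metric with $H>0$ if and only if it is rational. In dimension three, Sha--Wang \cite{SW26} found a uniruled manifold on which all K\"ahler metrics have negative total scalar curvature, and a rational example has been announced by Lee \cite{Lee26}. These examples point to a criterion finer than rational connectedness, involving for instance intersection numbers or stability.

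\begin{question}\label{Q}
Is there an algebro-geometric characterization of the projective manifolds which admit a K\"ahler metric with $H>0$?
\end{question}

A condition formulated in terms of rational curves, positivity or cohomology of coherent sheaves, intersection numbers, or algebraic stability is unchanged when a field automorphism of $\C$ is applied to the equations of the manifold. We show that the existence of a metric with $H>0$ fails this test. The obstruction applies even to the much weaker condition $S_{n-1}\geq0$ of Ni--Zheng \cite{NZ22}, which asks that $H$ have non-negative average on each tangent hyperplane. Our main result is

\begin{theorem}\label{main}
For every $n\geq3$, there exist a Zariski open set $T\subset\mathbb A^1_\Q$, a smooth projective morphism $\sX\to T$ over $\Q$ whose complex fibers $X_\lambda$ are rational $n$-folds, and two open discs $U_+,U_-\subset T(\C)$ with real centers, such that
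\begin{enumerate}
\item for $\lambda\in U_+$, $X_\lambda$ has a K\"ahler metric with $H>0$;
\item for $\lambda\in U_-$, $X_\lambda$ has no K\"ahler metric with $S_{n-1}\geq0$, and in particular none with $H\geq0$.
\end{enumerate}
\end{theorem}

\noindent As an application, the existence of these metrics can be prescribed independently at the infinite places of a number field.

\begin{corollary}\label{galois}
Let $n\geq3$, let $F$ be a number field, and let $\Sigma$ be any set of archimedean places of $F$. There is a smooth projective $n$-fold $X$ over $F$ such that the complex manifold $X_v$ has a K\"ahler metric with $H>0$ for $v\in\Sigma$, and has no K\"ahler metric with $S_{n-1}\geq0$ for the other archimedean places $v$. The manifolds $X_v$ are rational and deformation equivalent to one another.
\end{corollary}

\noindent Taking $F=\Q(\sqrt2)$, we answer Question \ref{Q} in the negative.

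\begin{corollary}\label{no}
In each dimension $n\geq3$, the existence of a K\"ahler metric with $H>0$ on a projective manifold is invariant neither under $\mathrm{Aut}(\C)$ nor under deformation. The same is true for $H\geq0$, and for $S_j>0$ and $S_j\geq0$ with $1\leq j\leq n-1$.
\end{corollary}

\noindent For $H>0$ the bound $n\geq3$ is optimal, by the theorem of Hitchin and Zhang.

The analytic ingredient is the following inequality, which we prove in a more general form in Theorem \ref{key}. Here $\xi=c_1(\sO_E(1))$.

\begin{theorem}\label{bundle}
Let $E$ be a Griffiths semi-positive bundle of rank two over a compact K\"ahler manifold $B$ of dimension $m\geq1$, and let $f:Y\to B$ be its bundle of one-dimensional quotients. Let $\beta$ be a real $(1,1)$-class such that $\beta+2K_B$ is K\"ahler. If the class $\xi+f^*\beta$ contains a K\"ahler metric $\omega$ with $H\geq0$, then
$$c_1(Y)\cdot[\omega]^m\geq\varepsilon_m(\beta+2K_B)^m,$$
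where $\varepsilon_m>0$ depends only on $m$.
\end{theorem}

Let us indicate how this is used when $n=3$. On the toric threefold defined by $\sO(k,0)\oplus\sO(0,k)$ over $\P^1\times\P^1$, the classes $\xi+f^*\beta$ with $\beta$ bounded have total scalar curvature $O(k)$. We deform the bundle to one whose positivity is of order $k$. The inequality then requires total scalar curvature of order $k^2$, so these classes are obstructed. Classes with $\beta$ large do contain metrics with $H>0$ (\cite{AHZ18}). We remove them from the K\"ahler cone by a sequence of blow-ups and two flops, performed in the whole family.

\begin{remark}
The existence part of Theorem \ref{main} uses Zhang's theorem on toric manifolds, and follows his method of deforming from a toric fiber. The contrast between Zariski openness and the behavior of a curvature condition was used by Du--Xie \cite{DX26} to disprove Griffiths' conjecture on ample bundles. Pull-backs by power maps of $\P^1\times\P^1$ were used for the same purpose in \cite{OAI26}. In Section \ref{lower}, the Bochner inequality with a partial trace is of the kind used in \cite{Yan18,NZ22}, and comparison with an auxiliary Monge--Amp\`ere equation is a device familiar from \cite{CC21,GPT23}.
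\end{remark}

Organization. Section \ref{pre} fixes conventions and states the results we quote. Section \ref{lower} contains the proof of Theorem \ref{bundle}. The family $\sX$ is constructed in Section \ref{family}, and the K\"ahler classes of its fibers are estimated in Section \ref{classes}. Theorem \ref{main} and its corollaries are proved in Section \ref{proof}. Section \ref{open} lists some questions which remain open.

\section{Background materials}\label{pre}

Let $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ be a K\"ahler metric in dimension $n$, with curvature tensor $R$. For a unit vector $v$, we put $H(v)=R(v,\bar v,v,\bar v)$. If $\Pi$ is a tangent $j$-plane with unitary basis $e_1,\dots,e_j$, we put
$$S_j(\Pi)=\sum_{\alpha,\beta=1}^jR(e_\alpha,\bar e_\alpha,e_\beta,\bar e_\beta).$$
By Berger's formula, $S_j(\Pi)$ is $j(j+1)/2$ times the mean of $H$ over the unit sphere of $\Pi$. Thus positivity (resp.\ semi-positivity) of $S_j$ implies that of $S_{j+1}$. We have $S_1=H$, and $s=S_n$ is the scalar curvature. On a compact manifold $X$,
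\begin{equation}\label{total}
\int_Xs\,\omega^n=2\pi n\,c_1(X)\cdot[\omega]^{n-1}.
\end{equation}
On a complex curve in $X$, the form $\omega$ restricts to the area form. By the Gauss equation, the Gaussian curvature $K$ of the curve is at most the value of $H$ on its tangent line. We write $K^+=\max(K,0)$ and $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, so that $\omega_{FS}=dd^c\log(1+|z|^2)$ has area one on $\P^1$.

\begin{lemma}\label{linear}
Let $n\geq2$. There is a constant $C_n>0$ such that $S_{n-1}\geq0$ implies $|H|\leq C_ns$. In particular, it implies $s\geq0$.
\end{lemma}

\begin{proof}
At a given point, consider the polynomial
$$P(v)=s|v|^4-2\Ric(v,\bar v)|v|^2+R(v,\bar v,v,\bar v).$$
For $|v|=1$ we have $P(v)=S_{n-1}(v^\perp)\geq0$. With $\Delta=\sum\partial^2/\partial v^i\partial\bar v^i$ in unitary coordinates,
$$\Delta P=2n\left(s|v|^2-\Ric(v,\bar v)\right),\qquad \Delta^2P=2n(n-1)s.$$
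Hence $s$, $\Ric$ and $H$ depend linearly on $P$, and the mean of $P$ over the unit sphere is a fixed positive multiple of $s$. Since $P\geq0$, this mean is the $L^1$ norm of $P$. The lemma follows because all norms on a finite-dimensional space are equivalent.
\end{proof}

We shall use the following known results.

\begin{theorem}[Zhang \cite{Zha26}]\label{toric}
Every projective toric manifold has a K\"ahler metric with $H>0$.
\end{theorem}

\begin{theorem}[Huber \cite{Hub54}]\label{huber}
Let $D$ be a closed disc with a smooth Riemannian metric, of area $a$ and boundary length $\ell$. Then $\ell^2\geq2a\left(2\pi-\int_DK^+dA\right)$.
\end{theorem}

\begin{theorem}[Yau \cite{Yau78}, Ko\l odziej \cite{Kol98}]\label{MA}
Let $(B,\eta)$ be a compact K\"ahler manifold of dimension $m$, and let $\chi_0$ be a smooth closed real $(1,1)$-form whose class is K\"ahler. For every smooth $F>0$ with $\int F\eta^m=\int\chi_0^m$, there is a K\"ahler form $\chi=\chi_0+dd^c\psi$ with $\chi^m=F\eta^m$ and $\sup\psi=0$. For each $p>1$, $\sup|\psi|$ is bounded in terms of $\eta$, $\chi_0$, $p$ and an upper bound for $\|F\|_{L^p}$.
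\end{theorem}

\begin{theorem}[Fujiki--Nakano \cite{FN71}]\label{FN}
Let $G$ be a smooth divisor in a complex manifold $W$. Suppose that $G\to N$ is a $\P^1$-bundle and that $\sO(G)$ has degree $-1$ on its fibers. Then $W$ is the blow-up of a complex manifold along $N$, with exceptional divisor $G\to N$.
\end{theorem}

Finally, we recall two facts about a smooth complete toric variety (\cite[\S6.3, \S9.2]{CLS11}). A divisor class is ample if and only if it is positive on the finitely many torus-invariant curves. A nef line bundle is globally generated and has no higher cohomology.

\section{Total scalar curvature on $\P^1$-bundles}\label{lower}

In this section, we prove a lower bound for the total scalar curvature and deduce Theorem \ref{bundle}. We begin on a single fiber.

\begin{definition}
A smooth real $(1,1)$-form $\theta$ on a smooth rational curve has \emph{distortion at most $A$} if, under some biholomorphism with $\P^1$,
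$$\theta=\omega_{FS}+dd^ch\quad\text{with}\quad\max h-\min h\leq A.$$
A form on a $\P^1$-bundle has distortion at most $A$ if its restriction to every fiber does.
\end{definition}

The next lemma says that a definite amount of positive curvature lies where the potential is near its minimum. It makes no assumption on the curvature.

\begin{lemma}\label{fiber}
Let $\omega=\theta+dd^c\phi$ be a K\"ahler form on $\P^1$, where $\theta$ has distortion at most $A$. Then for every $y\in\P^1$,
$$\int_{\P^1}K^+e^{-(\phi-\phi(y))/2}\,\omega\geq\pi e^{-A/2}.$$
\end{lemma}

\begin{proof}
Write $\omega=\omega_{FS}+dd^c(\phi+h)$. After a rotation, $\phi+h$ attains its minimum at $z=0$. The function
$$w=\phi+h-(\phi+h)(0)+\log(1+|z|^2)$$
is non-negative and proper on $\C$. It satisfies $w(0)=0$, $dd^cw=\omega$ and $\phi-\phi(y)\leq w+A$. It is therefore enough to show that $\int K^+e^{-w/2}\omega\geq\pi$.

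For $t>0$, let $a(t)=\int_{\{w<t\}}\omega$ and $\mu(t)=\int_{\{w<t\}}K^+\omega$. Let $t$ be a regular value, and let $\ell(t)$ be the length of $\{w=t\}$. Stokes' theorem and the coarea formula give
$$\int_{\{w=t\}}|\nabla w|=4\pi a(t),\qquad\int_{\{w=t\}}|\nabla w|^{-1}=a'(t),$$
and so $\ell^2\leq4\pi aa'$. Since $w$ is subharmonic, every component of $\{w<t\}$ is a disc. Summing Theorem \ref{huber} over the components, we get $\ell^2\geq2a(2\pi-\mu)$. Hence $a'\geq1-\mu/2\pi$ for almost every $t>0$. The total area is one, so
$$1\geq\int_0^\infty e^{-t/2}a'(t)\,dt\geq2-\frac1{2\pi}\int_0^\infty e^{-t/2}\mu(t)\,dt=2-\frac1\pi\int K^+e^{-w/2}\,\omega.\qedhere$$
\end{proof}

Now let $(B,\eta)$ be a compact K\"ahler manifold of dimension $m\geq1$, and let $f:Y\to B$ be a holomorphic $\P^1$-bundle. Let $B^\circ\subset B$ be the complement of a possibly empty divisor, and let $\omega$ be a K\"ahler metric on $Y^\circ=f^{-1}(B^\circ)$. We denote by $Q\subset T_{Y^\circ}$ the $\omega$-orthogonal complement of the fibers. Define smooth functions $J>0$ on $Y^\circ$ and $V$ on $B^\circ$ by
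$$(\omega|_Q)^m=J\,(f^*\eta|_Q)^m,\qquad V(x)=\int_{f^{-1}(x)}sJ\,\omega.$$
Then
\begin{equation}\label{push}
\omega^{m+1}=(m+1)J\,f^*\eta^m\wedge\omega,\qquad f_*(s\,\omega^{m+1})=(m+1)V\eta^m.
\end{equation}

\begin{theorem}\label{key}
Suppose that $\omega$ has $S_m\geq0$ and that the following conditions hold.
\begin{enumerate}
\item We have $\omega=\theta+f^*\beta+dd^c\phi$ with $\phi\in C^\infty(Y^\circ)$. Here $\theta\geq0$ is a smooth closed $(1,1)$-form on $Y$ with distortion at most $A$, and $\beta$ is a smooth closed real $(1,1)$-form on $B$ such that $[\beta]+2K_B$ is a K\"ahler class.
\item The function $\log J+\phi/2$ has compact sublevel sets in $Y^\circ$.
\item $V\in L^p(B,\eta^m)$ for some $p>1$.
\end{enumerate}
Then, with $\kappa=\pi e^{-A/2}/C_{m+1}$,
$$\int_{Y^\circ}s\,\omega^{m+1}\geq(m+1)\,\kappa\,([\beta]+2K_B)^m.$$
\end{theorem}

\begin{proof}
Let $\rho=-dd^c\log\det\eta$, which represents $-K_B$, and let $\tr_Q$ denote the trace with respect to $\omega$ over $Q$. We first show that
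\begin{equation}\label{bochner}
\tr_Q\,dd^c\log J\leq\tr_Q\,f^*\rho.
\end{equation}
In local coordinates on $B$, put $\tau=f^*(dz^1\wedge\cdots\wedge dz^m)$, so that
$$\log J=-\log|\tau|^2_\omega-\log\det\eta.$$
Let $e_1,\dots,e_{m+1}$ be a unitary basis at a point, with $e_1,\dots,e_m\in Q$. The holomorphic form $\tau$ annihilates the vertical vector $e_{m+1}$, so it is a multiple of $e^1\wedge\cdots\wedge e^m$ there. The Bochner formula gives
$$\sum_{i=1}^m\left(\partial\bar\partial\log|\tau|^2\right)(e_i,\bar e_i)\geq\sum_{i,j=1}^mR(e_i,\bar e_i,e_j,\bar e_j)=S_m(Q)\geq0,$$
which proves \eqref{bochner}.

Next, let $\chi=\beta-2\rho+dd^c\psi$ be any K\"ahler form on $B$ in the class $[\beta]+2K_B$. By (2), the function
$$\Phi=\log J+\tfrac12(\phi-f^*\psi)$$
attains its minimum at some $y\in Y^\circ$. We claim that
\begin{equation}\label{contact}
V\eta^m\geq\kappa\,\chi^m\quad\text{at }x=f(y).
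\end{equation}
Indeed, by \eqref{bochner} and $\theta\geq0$, we have at $y$
$$0\leq2\,\tr_Q\,dd^c\Phi\leq\tr_Q(\omega-f^*\chi)=m-\tr_Qf^*\chi.$$
The arithmetic--geometric mean inequality yields $\chi^m\leq J(y)\eta^m$ at $x$. On the fiber over $x$, the inequality $\Phi\geq\Phi(y)$ reads $J\geq J(y)e^{-(\phi-\phi(y))/2}$. Moreover, $K^+\leq C_{m+1}s$ on this fiber, by the Gauss equation and Lemma \ref{linear}. Lemma \ref{fiber} now gives $V(x)\geq\kappa J(y)$, and \eqref{contact} follows.

Suppose that the theorem fails. By \eqref{push}, $\int V\eta^m<\kappa([\beta]+2K_B)^m$. Choose $\zeta_j\in C_c^\infty(B^\circ)$ with $0\leq\zeta_j\leq1$, such that $\zeta_j=1$ on any given compact subset of $B^\circ$ for large $j$. There are constants $c_j>0$ such that
$$F_j=\kappa^{-1}\zeta_jV+c_j\quad\text{satisfies}\quad\int_BF_j\eta^m=([\beta]+2K_B)^m.$$
Since $V\geq0$, the $F_j$ are smooth and positive, and by (3) they are bounded in $L^p$. Theorem \ref{MA} provides K\"ahler forms $\chi_j=\beta-2\rho+dd^c\psi_j$ with $\chi_j^m=F_j\eta^m$ and with $\psi_j$ uniformly bounded. By (2), the corresponding minimum points $y_j$ stay in a fixed compact subset of $Y^\circ$. Hence $\zeta_j(f(y_j))=1$ for large $j$. At this point \eqref{contact} says that $V\geq V+\kappa c_j$, which is absurd.
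\end{proof}

\noindent\emph{The proof of Theorem \ref{bundle}.} A Griffiths semi-positive metric on $E$ induces a semi-positive form $\theta$ in the class $\xi$, which is a Fubini--Study form on each fiber. We apply Theorem \ref{key} with $B^\circ=B$ and $A=0$, and use \eqref{total}. \qed

\section{A family of rational manifolds with a toric fiber}\label{family}

In this section, we construct the family in Theorem \ref{main}. It depends on an odd integer $d\geq1$, which will be chosen in Section \ref{proof}. We put
$$k=3d,\qquad r=n-3,\qquad B=\P^1\times\P^1\times\P^r.$$
Let $H_1,H_2,H_3$ be the hyperplane classes of the factors, with $H_3=0$ if $r=0$. We use the same letters for their pull-backs.

\medskip
\noindent\textbf{4.1. The $\P^1$-bundles.} Let $[t_0:t_1]$ and $[u_0:u_1]$ be coordinates on $\P^1\times\P^1$. The bundle of one-dimensional quotients of $\sO(d,0)^{\oplus2}\oplus\sO(0,d)^{\oplus2}$ has a tautological class $\xi$. Its fiber coordinates are sections $x_0,x_1$ of $\xi-dH_1$ and $y_0,y_1$ of $\xi-dH_2$. For $\lambda\in\C$, consider the equations
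\begin{equation}\label{eqs}
\begin{aligned}
t_1^{2d}x_0-t_0^{2d}x_1+\lambda\,(t_0^du_0^d\,y_0+t_1^du_1^d\,y_1)&=0,\\
u_1^{2d}y_0-u_0^{2d}y_1+\lambda\,(t_0^du_0^d\,x_0+t_1^du_1^d\,x_1)&=0.
\end{aligned}
\end{equation}
They are exchanged by the symmetry $(t,x)\leftrightarrow(u,y)$. Let $T_0\subset\mathbb A^1_\Q$ be the set of parameters for which they are linearly independent over every point of $\P^1\times\P^1$. It is Zariski open, contains $0$, and does not depend on $d$. For $\lambda\in T_0(\C)$, the equations define a $\P^1$-bundle $P_{\lambda,d}$ over $\P^1\times\P^1$. It is the pull-back of $P_{\lambda,1}$ under the map $(t_i,u_i)\mapsto(t_i^d,u_i^d)$.

For $\lambda=0$, the solutions are $x_i=t_i^{2d}x$ and $y_i=u_i^{2d}y$. So $P_{0,d}$ is the toric threefold associated with $\sO(k,0)\oplus\sO(0,k)$. By deformation invariance, on every $P_{\lambda,d}$ we have
\begin{equation}\label{ring}
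\xi^3=k^2,\quad\xi^2H_1=\xi^2H_2=k,\quad\xi H_1H_2=1,\quad c_1=2\xi-(k-2)(H_1+H_2).
\end{equation}

\begin{lemma}\label{ample}
If $\lambda\in T_0(\C)$ is nonzero, then $\xi$ is ample on $P_{\lambda,1}$.
\end{lemma}

\begin{proof}
Since $\xi$ is globally generated, it suffices to exclude an irreducible curve $\gamma$ with $\xi\cdot\gamma=0$. If some $x_i$ is not identically zero on $\gamma$, then $(\xi-H_1)\cdot\gamma\geq0$, so $t$ is constant on $\gamma$. The same holds for $y$ and $u$. The curve $\gamma$ is not a fiber. By symmetry we may therefore assume that, on $\gamma$, $y_0=y_1=0$, $t$ is constant and $u$ is not. The first equation gives $[x_0:x_1]=[t_0^2:t_1^2]$. The second then gives $t_0^3u_0+t_1^3u_1=0$ for all $u$, which is impossible.
\end{proof}

We set $Y_\lambda=P_{\lambda,d}\times\P^r$, with its projection $f:Y_\lambda\to B$. Let $D_1=\{t_0=0\}$ and $D_2=\{u_0=0\}$. Choose coordinate points $o_1,o_2\in\P^r$, distinct if $r\geq1$, and put
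$$\Gamma_1=\{t_0=x_1=0\}\times\{o_1\},\qquad\Gamma_2=\{u_0=y_1=0\}\times\{o_2\}.$$
Solving \eqref{eqs} with $t=[0:1]$ and $x_1=0$, we find exactly one point in each fiber:
$$(x_0,x_1,y_0,y_1)=(-\lambda u_1^{3d},\,0,\,u_0^{2d},\,u_1^{2d}).$$
Thus $\Gamma_1$ is a section over the $u$-line. It is disjoint from $\Gamma_2$, since $y_1\neq0$ at $u_0=0$. We have
\begin{equation}\label{degrees}
\xi\cdot\Gamma_1=k,\quad H_2\cdot\Gamma_1=1,\quad H_1\cdot\Gamma_1=H_3\cdot\Gamma_1=0,\quad c_1(Y_\lambda)\cdot\Gamma_1=k+2.
\end{equation}
Moreover, $\Gamma_1$ is the transversal intersection of $n-1$ divisors: $D=D_1$, $Z=\{x_1=0\}$, and the coordinate hyperplanes $\Pi_1,\dots,\Pi_r$ through $o_1$. On $\Gamma_1$ the divisor $Z$ has degree $k$, and the others have degree $0$.

\medskip
\noindent\textbf{4.2. The blow-ups.} We describe a sequence of blow-ups over $\Gamma_1$; the symmetric one is performed over $\Gamma_2$. At each stage there are $n-1$ \emph{marked divisors}, still called $D,Z,\Pi_1,\dots,\Pi_r$. They meet transversally in a \emph{marked curve}, which maps isomorphically to $\Gamma_1$. The \emph{degree} of a marked divisor means its degree on the marked curve.

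Suppose we blow up the intersection of some of the marked divisors, and let $F$ be one of these, of degree $e$. To \emph{replace} $F$ is to mark the exceptional divisor in its place, together with the strict transforms of the other marked divisors. The strict transform of $F$ misses the new marked curve. Hence the exceptional divisor has degree $e$, and the degrees of the other marked divisors which contained the center decrease by $e$.

\begin{enumerate}
\item[Step 1.] (Omitted if $r=0$.) Blow up the marked curve and replace $\Pi_1$. Do this $k$ times. The degrees do not change.
\item[Step 2.] Blow up the point of the marked curve over $u_1=0$, and mark the strict transforms. Do this $k+2$ times. Now $Z$ has degree $-2$, and the others have degree $-(k+2)$.
\item[Step 3.] Blow up the marked curve and replace $Z$. Do this $(k+1)/2$ times; recall that $k$ is odd. Now $Z$ has degree $-2$, and the others have degree $-1$.
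\item[Step 4.] Blow up $Z\cap D$, which is a projective subbundle of the last exceptional divisor $Z$, and replace $D$. Now all the degrees are $-1$.
\item[Step 5.] Blow up the marked curve, whose normal bundle is $\sO(-1)^{\oplus(n-1)}$.
\end{enumerate}

Let $p:W_\lambda\to Y_\lambda$ be the result of the two sequences. It is an isomorphism over the complement of $\Gamma_1\cup\Gamma_2$. The last exceptional divisor over $\Gamma_i$ is $G_i\cong\P^1\times\P^{n-2}$, with normal bundle $\sO(-1,-1)$. By Theorem \ref{FN}, we may contract the curves $\ell_i=\P^1\times\{\mathrm{pt}\}\subset G_i$. We obtain a compact complex manifold $X_\lambda$ and a map
$$q:W_\lambda\to X_\lambda,$$
which is the blow-up of two disjoint copies of $\P^{n-2}$.

For $\lambda=0$, all the centers are torus-invariant. The ray generator of $G_i$ is the sum of those of the two invariant divisors which meet $\ell_i$ transversally. So $q$ is the inverse of a star subdivision, and $X_0$ is a smooth complete toric variety.

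\begin{lemma}\label{proj}
The toric manifold $X_0$ is projective.
\end{lemma}

\begin{proof}
We write $\sE_j$ for the total transform of the $j$-th exceptional divisor over $\Gamma_1$ or $\Gamma_2$. In this proof, sums include both sequences, with equal coefficients.

Let $Y'$ be the manifold obtained after Steps 1 and 2. Choose rational numbers $1>m_1>m_2>\cdots>0$, one for each blow-up in these steps, so that the $k+2$ numbers belonging to Step 2 have sum $k+\frac32$. Put
$$L=\xi+\tfrac32(H_1+H_2)+(2k+2)H_3,\qquad\Omega'=L-\sum m_j\sE_j.$$
Then $\Omega'$ has degree zero on the two marked curves. We claim that it is positive on every other invariant curve of $Y'$. Such a curve is the strict transform of a curve of one of three kinds.
\begin{enumerate}
\item[(a)] An invariant curve $\gamma\neq\Gamma_1,\Gamma_2$ of $Y_0$. Here $L\cdot\gamma\geq1$, and $\gamma$ meets the first center of at most one of the two sequences. If $\gamma$ is a line in the factor $\P^r$, it has degree $2k+2$ and loses less than one at each of at most $2k+2$ centers. Otherwise it meets no center after the first, and loses at most $m_1<1$.
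\item[(b)] A line in a fiber of the $j$-th exceptional divisor. It meets no center after the $(j+1)$-st, so its degree is $m_j$ or $m_j-m_{j+1}$.
\item[(c)] An unmarked invariant section in the $j$-th exceptional divisor of Step~1. It misses all later centers, and its degree is $k+\frac32$ or $k+\frac32-km_j$.
\end{enumerate}
This proves the claim.

Let $Y''\to Y'$ be given by Steps 3 and 4. Put $M=-\sum\varepsilon_j\sE_j$, where the sum is over these steps and the rational numbers $\varepsilon_j>0$ decrease sufficiently fast. Then $M$ is positive on the curves contracted by $Y''\to Y'$. Let $\gamma$ be an unmarked invariant curve of $Y''$ which maps onto a marked curve of $Y'$, and let $\Gamma''$ be the corresponding marked curve of $Y''$. Consider the first blow-up, say the $j$-th, after which the images of $\gamma$ and $\Gamma''$ differ. The image of $\gamma$ is then the section which would have been marked had we replaced another divisor containing the center. In Steps 3 and 4, the replaced divisor has strictly larger degree than the other marked divisors containing the center. Therefore $\sE_j\cdot\gamma<\sE_j\cdot\Gamma''$, and so $M\cdot\gamma>M\cdot\Gamma''$.

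After adding multiples of $H_1$ and $H_2$ to $M$, we may assume that $M$ vanishes on both marked curves. For small $\varepsilon>0$, the class $\Omega'+\varepsilon M$ then vanishes on these two curves and is positive on all other invariant curves of $Y''$. Its pull-back to $W_0$ is trivial on $G_1$ and $G_2$, so it descends to $X_0$. There it vanishes on the lines in the two copies of $\P^{n-2}$ and is positive on the remaining invariant curves. The class $-(H_1+H_2+G_1+G_2)$ has degree $0$ on each $\ell_i$, so it also descends to $X_0$, and it has degree $1$ on those lines. Adding a small positive multiple of it, we obtain an ample class.
\end{proof}

\begin{proposition}\label{alg}
There is a Zariski open neighborhood $T\subset T_0$ of $0$ such that the $X_\lambda$, $\lambda\in T(\C)$, are the fibers of a smooth projective morphism $\sX\to T$ defined over $\Q$.
\end{proposition}

\begin{proof}
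All the centers are defined over $\Q$ and smooth over $T_0$. So the $W_\lambda$ form a smooth projective family $\sW\to T_0$ over $\Q$, with divisors $\sG_i\cong\P^1\times\P^{n-2}\times T_0$. By Lemma \ref{proj}, there is an ample line bundle on $X_0$ whose pull-back $M_0$ to $W_0$ is such that $M_0-G_1-G_2$ is ample. The group $\mathrm{Pic}(W_0)$ is generated by $\xi$, the $H_i$ and the exceptional divisors. Hence $M_0$ extends to a line bundle $\sM$ on $\sW$.

As $M_0$ is nef on a toric manifold, it is globally generated and has no higher cohomology. By cohomology and base change, $\sM$ is globally generated over a Zariski neighborhood $T$ of $0$. After shrinking $T$, the class $\sM-\sG_1-\sG_2$ is relatively ample. Let $\sW|_T\to\sX$ be the Stein factorization of the $T$-morphism defined by $\sM$. Then $\sX$ is normal and projective over $T$.

A contracted curve has negative degree with respect to $\sG_1+\sG_2$, so it lies in some $\sG_i$. On $\sG_i$, the bundle $\sM$ is pulled back from an ample bundle on $\P^{n-2}$. Thus the contracted curves are exactly the curves $\ell_i$. By normality, $\sX(\C)$ is the complex manifold obtained by applying Theorem \ref{FN} to the total space. The centers $\P^{n-2}\times T$ are smooth over $T$, so $\sX\to T$ is smooth, and its fibers are the $X_\lambda$.
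\end{proof}

\section{K\"ahler classes on the fibers}\label{classes}

In this section, we show that every K\"ahler class on $X_\lambda$ has small total scalar curvature. We assume $d\geq3$, fix $\lambda\in T(\C)$, and drop it from the notation.

Let $\omega$ be a K\"ahler metric on $X$, scaled so that a general fiber of $f$ has area one. We write
\begin{equation}\label{class}
q^*[\omega]=p^*L-N,\qquad L=\xi+aH_1+bH_2+cH_3,
\end{equation}
where $N$ is a $p$-exceptional real divisor. If $r\geq1$, then $c>0$ is the area of a general line in the factor $\P^r$. If $r=0$, we put $c=1$.

\begin{proposition}\label{cone}
There is a constant $C$, depending only on $n$, such that
\begin{enumerate}
\item $N\leq2p^*(D_1+D_2)$ and $G_1+G_2\leq p^*(D_1+D_2)$;
\item $c\geq k/3$ if $r\geq1$;
\item $c_1(X)\cdot[\omega]^{n-1}\leq Ck\,c^r$;
\item if $c_1(X)\cdot[\omega]^{n-1}\geq0$, then $a,b\geq-C$.
\end{enumerate}
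\end{proposition}

\begin{proof}
Consider first any nef class $\Omega=p^*L-N$ on $W$, with $L$ of the form \eqref{class}. Write the part of $N$ over $\Gamma_1$ as $\sum_{j=1}^\nu m_j\sE_j$, in terms of total transforms. We claim that
\begin{equation}\label{mult}
1\geq m_1\geq\cdots\geq m_\nu\geq0,\qquad m_1+\cdots+m_k\leq c\ \text{ if }r\geq1,
\end{equation}
and that, for every divisor class $M$ on $Y$ with $M\cdot\Gamma_1\geq0$ and $M\cdot\Gamma_2\geq0$,
\begin{equation}\label{excess}
p^*M\cdot\Omega^{n-1}\leq M\cdot L^{n-1}.
\end{equation}
By continuity, we may assume that $\Omega$ is ample and rational.

Represent $\Omega$ by a rational multiple $\Theta$ of a general very ample divisor, and let $\Theta_j$ be its image on the $j$-th blow-up over $\Gamma_1$. Then $m_j\geq0$ is the multiplicity of $\Theta_{j-1}$ along the $j$-th center. Let $\gamma$ be a curve which meets this center and is not contained in the images of the centers from the $j$-th on. Then $\gamma\not\subset\Theta_{j-1}$, so $m_j\leq\Theta_{j-1}\cdot\gamma$. For $j=1$ we take a fiber of $f$, and get $m_1\leq1$. For $j>1$, the $j$-th center meets some fiber of the previous exceptional divisor, and the images of the remaining centers meet that fiber in a proper linear subspace. We take a general line in the fiber through a point of the $j$-th center, and get $m_j\leq m_{j-1}$. If $r\geq1$, take the line in the factor $\P^r$ which passes through a point of $\Gamma_1$ and lies in $\Pi_2,\dots,\Pi_r$. Its strict transforms meet all the centers of Step~1 transversally, and the degree of $\Theta_k$ on the last of them is $c-m_1-\cdots-m_k\geq0$. This proves \eqref{mult}.

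For \eqref{excess}, take $n-1$ general divisors like $\Theta$. Their images in $Y$ intersect properly, since $p$ is an isomorphism outside two curves. The intersection cycle is the image of the intersection on $W$, plus a non-negative combination of $\Gamma_1$ and $\Gamma_2$. This gives \eqref{excess}.

From now on, $\Omega=q^*[\omega]$. Each center in Steps 1--4 lies in the strict transform of $D_1$, so $\sum_{j<\nu}\sE_j\leq p^*D_1$. The last center lies in the previous exceptional divisor, so $G_1=\sE_\nu\leq\sE_{\nu-1}$. Together with \eqref{mult} and the symmetry, this proves (1).

Since $q$ contracts $\ell_1$, we have $\Omega\cdot\ell_1=0$. The curve $\ell_1$ maps isomorphically onto the marked curve at every stage. So $\sE_j\cdot\ell_1$ equals $0$ in Step~1, equals $1$ in Step~2, and is negative in Steps 3--5. By \eqref{mult}, each of the $k+2$ multiplicities in Step~2 is at most $1$, and at most $c/k$ if $r\geq1$. As $L\cdot\Gamma_1=k+b$, we obtain
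$$k+b\leq k+2,\qquad\text{and}\qquad k+b\leq(k+2)c/k\ \text{ if }r\geq1.$$
On the other hand, \eqref{excess} for $M=H_1$ gives $0\leq\binom{n-1}2(k+2b)c^r$. By symmetry,
\begin{equation}\label{ab}
-k/2\leq a,b\leq2.
\end{equation}
If $r\geq1$, it follows that $c\geq k^2/(2k+4)\geq k/3$, which is (2).

The divisor $K_W-p^*K_Y$ is effective and $\Omega$ is nef. Using \eqref{degrees} and \eqref{excess}, we get
$$c_1(X)\cdot[\omega]^{n-1}=c_1(W)\cdot\Omega^{n-1}\leq p^*c_1(Y)\cdot\Omega^{n-1}\leq c_1(Y)\cdot L^{n-1}.$$
By \eqref{ring}, the last number equals
$$\binom{n-1}2c^r\left[(k+2+2a)(k+2+2b)-k^2-4+\frac{r(r+1)}{3c}\,v\right],$$
where $v=\frac32(k+2a)(k+2b)-\frac12k^2$ is the cube of $\xi+aH_1+bH_2$ on $P_{\lambda,d}$. By \eqref{ab} and (2), the term containing $v$ is at most $C'k$, with $C'$ depending only on $n$. Both $k+2+2a$ and $k+2+2b$ lie in $[2,k+6]$. So the bracket is at most $12k+32+C'k$, which proves (3). If the bracket is non-negative, then $(k+2+2a)(k+6)\geq k^2-C'k$. Hence $2a\geq-8-C'$, and the same holds for $b$. This proves (4).
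\end{proof}

\section{The proof of the main theorem}\label{proof}

In this section, we combine Theorem \ref{key} and Proposition \ref{cone}. Let $\eta_i$ be the Fubini--Study form in the class $H_i$, and let $\eta=\eta_1+\eta_2+\eta_3$. We regard $\sigma=t_0u_0$ as a section of $H_1+H_2$ with its standard norm, and put $B^\circ=\{\sigma\neq0\}$. On $B^\circ$ we have $dd^c\log|\sigma|^2=-\eta_1-\eta_2$.

\medskip
\noindent\emph{The proof of Theorem \ref{main}.} Fix a nonzero real number in $T_0(\C)$, and a small closed disc $U\subset T_0(\C)\setminus\{0\}$ around it. By Lemma \ref{ample}, the class $\xi$ on $P_{\lambda,1}$ contains a K\"ahler form $\theta_\lambda$, which we can choose smoothly in $\lambda\in U$. By compactness, there are constants $\delta>0$ and $A$ such that, for all $\lambda\in U$, the form $\theta_\lambda-\delta(\eta_1+\eta_2)$ is semi-positive and has distortion at most $A$.

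The map $Y_\lambda\to P_{\lambda,1}$ is an isomorphism on each fiber of $f$. Pulling back this form, we obtain a closed form $\theta\geq0$ on $Y_\lambda$ with distortion at most $A$ and
$$[\theta]=\xi-\delta d\,(H_1+H_2).$$
The constants $\delta$ and $A$ do not depend on $d$.

We claim that, if $d$ is large in terms of $n$, $\delta$ and $A$, then no $X_\lambda$ with $\lambda\in U\cap T(\C)$ has a K\"ahler metric with $S_{n-1}\geq0$. Suppose that $\omega$ is such a metric, normalized as in \eqref{class}. By Lemma \ref{linear} and \eqref{total}, $c_1(X_\lambda)\cdot[\omega]^{n-1}\geq0$, so all the conclusions of Proposition \ref{cone} hold. We view $\omega$ as a metric on $Y^\circ=f^{-1}(B^\circ)$ and check the hypotheses of Theorem \ref{key}, with $m=n-1$. Below, $C_\omega$ denotes constants which may depend on all the data. They do not enter the final inequality.

(1) By the Poincar\'e--Lelong formula and the $\partial\bar\partial$-lemma on $W_\lambda$, we have on $Y^\circ$
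$$\omega=\theta+f^*\big((\delta d+a)\eta_1+(\delta d+b)\eta_2+c\eta_3\big)+dd^c\phi_0,$$
where $\phi_0$ is the sum of a smooth function on $W_\lambda$ and a logarithmic potential of the divisor $N$. Proposition \ref{cone}(1) gives $\phi_0\geq2\log|\sigma|^2-C_\omega$. Put
$$\phi=\phi_0-5\log|\sigma|^2,\qquad\beta=(\delta d+a-5)\eta_1+(\delta d+b-5)\eta_2+c\eta_3.$$
Then $\omega=\theta+f^*\beta+dd^c\phi$ on $Y^\circ$, and
$$[\beta]+2K_B=(\delta d+a-9)H_1+(\delta d+b-9)H_2+(c-2r-2)H_3.$$
Let $d$ be large in terms of $n$ and $\delta$. By Proposition \ref{cone}(2) and (4), the first two coefficients are at least $\delta d/2$, and the third is at least $c/2$ if $r\geq1$. So this class is K\"ahler, and
\begin{equation}\label{volume}
([\beta]+2K_B)^{n-1}\geq(\delta d/2)^2(c/2)^r.
\end{equation}

(2) Let $dV_W$ be a smooth volume form on $W_\lambda$. The Jacobian divisor of $q$ is $G_1+G_2$, so $|\sigma|^2dV_W\leq C_\omega\,q^*\omega^n$ by Proposition \ref{cone}(1). The form $p^*f^*\eta^{n-1}\wedge q^*\omega$ is smooth on $W_\lambda$. Hence $|\sigma|^2\leq C_\omega J$ by \eqref{push}, and
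$$\log J+\tfrac12\phi\geq-\tfrac12\log|\sigma|^2-C_\omega.$$
Thus $\log J+\phi/2$ has compact sublevel sets in $Y^\circ$.

(3) The function $s$ is bounded, and the Jacobian of $p$ vanishes only where $\sigma=0$. So $V\leq C_\omega|\sigma|^{-e}$ for some $e>0$, by \eqref{push}. For small $\varepsilon>0$,
$$\int_{B^\circ}V^{1+\varepsilon}\eta^{n-1}\leq C_\omega\int_{B^\circ}|\sigma|^{-e\varepsilon}V\eta^{n-1}\leq C_\omega\int_{W_\lambda}|\sigma|^{-e\varepsilon}dV_W<\infty.$$

Theorem \ref{key} therefore applies. Together with \eqref{total}, \eqref{volume} and Proposition \ref{cone}(3), it gives
$$\frac{e^{-A/2}}{2C_n}\left(\frac{\delta d}2\right)^2\left(\frac c2\right)^r\leq c_1(X_\lambda)\cdot[\omega]^{n-1}\leq3Cd\,c^r.$$
This bounds $d$ in terms of $n$, $\delta$ and $A$, and the claim follows.

Fix an odd $d$ for which the claim holds, and let $\sX\to T$ be the family of Proposition \ref{alg}. Its fibers are birational to the $Y_\lambda$, so they are rational. The complement of $T$ is finite, so $U\cap T(\C)$ contains an open disc $U_-$ with real center. This proves part (2) of the theorem.

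The fiber $X_0$ is a projective toric manifold. By Theorem \ref{toric}, it has a K\"ahler metric with $H>0$. By the stability theorem of Kodaira--Spencer \cite{KS60}, this metric extends to a smooth family of K\"ahler metrics on the nearby fibers. They still have $H>0$ for $\lambda$ in a small disc $U_+$ around $0$. This proves part (1). \qed

\medskip
\noindent\emph{The proof of Corollary \ref{galois}.} The discs $U_\pm$ are stable under complex conjugation and meet $\R$. Since $F$ is dense in $F\otimes_\Q\R$, there is $\lambda\in F$ whose image lies in $U_+$ at the places in $\Sigma$, and in $U_-$ at the other archimedean places. Then $\lambda\in T(F)$, and we let $X$ be the fiber over $\lambda$. The manifolds $X_v$ are fibers of one smooth projective family over the connected base $T(\C)$. \qed

\medskip
\noindent\emph{The proof of Corollary \ref{no}.} Take $F=\Q(\sqrt2)$, and let $\Sigma$ consist of one of its two real places. The two resulting manifolds are deformation equivalent, and they are conjugate under any automorphism of $\C$ sending $\sqrt2$ to $-\sqrt2$. Each curvature condition in the statement is implied by $H>0$ and implies $S_{n-1}\geq0$. So it can be realized on one of the two manifolds and not on the other. \qed

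\begin{remark}
Every $X_\lambda$ has K\"ahler classes with positive total scalar curvature. Indeed, $-K_{X_0}$ is effective and nonzero, and the intersection numbers of a relatively ample class are constant in the family. The obstruction on $U_-$ is therefore different from the one in \cite{SW26,Lee26}.
\end{remark}

\section{Further questions}\label{open}

Corollary \ref{no} excludes an algebraic condition which is both necessary and sufficient for $H>0$. It leaves room for necessary conditions stronger than rational connectedness. In particular, our examples are all rational, so they do not decide Yau's question whether $H>0$ implies unirationality.

They also have large Picard number, which suggests the following.

\begin{question}
Is the existence of a K\"ahler metric with $H>0$ invariant under $\mathrm{Aut}(\C)$ among Fano manifolds of Picard number one?
\end{question}

\noindent In dimension two, the manifolds are classified by \cite{Hit75,Zha26}, but one can still fix the K\"ahler class.

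\begin{question}
Let $L$ be an ample line bundle on a rational surface $X$. Is the existence of a metric with $H>0$ in $c_1(L)$ invariant under conjugation of the pair $(X,L)$?
\end{question}

\begin{thebibliography}{AHZ18}

\bibitem[AHZ18]{AHZ18} A. Alvarez, G. Heier and F. Zheng, \emph{On projectivized vector bundles and positive holomorphic sectional curvature}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem[CC21]{CC21} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (I): a priori estimates}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[CLS11]{CLS11} D. Cox, J. Little and H. Schenck, \emph{Toric varieties}, Grad. Stud. Math. 124, Amer. Math. Soc., 2011.

\bibitem[DX26]{DX26} Y.-H. Du and S.-Y. Xie, \emph{Ample vector bundles without Griffiths-semipositive metrics}, arXiv:2609.26504.

\bibitem[FN71]{FN71} A. Fujiki and S. Nakano, \emph{Supplement to ``On the inverse of monoidal transformation''}, Publ. Res. Inst. Math. Sci. \textbf{7} (1971/72), 637--644.

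\bibitem[GPT23]{GPT23} B. Guo, D. H. Phong and F. Tong, \emph{On $L^\infty$ estimates for complex Monge--Amp\`ere equations}, Ann. of Math. \textbf{198} (2023).

\bibitem[HW20]{HW20} G. Heier and B. Wong, \emph{On projective K\"ahler manifolds of partially positive curvature and rational connectedness}, Doc. Math. \textbf{25} (2020); arXiv:1509.02149.

\bibitem[Hit75]{Hit75} N. Hitchin, \emph{On the curvature of rational surfaces}, Proc. Sympos. Pure Math. \textbf{27} (1975), 65--80.

\bibitem[Hub54]{Hub54} A. Huber, \emph{On the isoperimetric inequality on surfaces of variable Gaussian curvature}, Ann. of Math. \textbf{60} (1954), 237--247.

\bibitem[KS60]{KS60} K. Kodaira and D. C. Spencer, \emph{On deformations of complex analytic structures, III}, Ann. of Math. \textbf{71} (1960), 43--76.

\bibitem[Ko\l98]{Kol98} S. Ko\l odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. \textbf{180} (1998), 69--117.

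\bibitem[Lee26]{Lee26} Lee, preprint, 2026, \url{https://hexagonmath.org/2612.03678v1}, as reported in \cite{Zha26}.

\bibitem[LZZ25]{LZZ25} C. Li, C. Zhang and X. Zhang, \emph{Mean curvature positivity and rational connectedness}, arXiv:2112.00488.

\bibitem[NZ22]{NZ22} L. Ni and F. Zheng, \emph{Positivity and the Kodaira embedding theorem}, Geom. Topol. \textbf{26} (2022); arXiv:1804.09696.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Ample rank-two bundles on the quadric surface without Griffiths-positive metrics}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[QSZ26]{QSZ26} C. Qing, H. Sun and X. Zhou, \emph{Uniform RC-positivity of tangent bundles}, arXiv:2609.27556.

\bibitem[SW26]{SW26} Z. Sha and J. Wang, \emph{Uniruledness and the sign of total scalar curvature}, arXiv:2609.26640.

\bibitem[Yan18]{Yan18} X. Yang, \emph{RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. \textbf{6} (2018), 183--212.

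\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\bibitem[Yau82]{Yau82} S.-T. Yau, \emph{Problem section}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 669--706.

\bibitem[Zha26]{Zha26} S. Zhang, \emph{Positive holomorphic sectional curvature on rational surfaces}, arXiv:2606.23333.

\end{thebibliography}

\end{document}
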